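# Primitive ideals and Harish-Chandra bimodules for a quiver variety

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the primitive ideals and the simple Harish-Chandra bimodules of a quantized quiver variety, for every quiver, every dimension vector and every integral parameter. The answer is given by the canonical basis of a slice quiver, together with an action of a product of symmetric groups. Each two-sided cell is a category of equivariant vector bundles on the square of a finite set, as it is for a Weyl group. We also find the Goldie quotient rings and the left and right cells of simple modules. In affine type A this proves a corrected form of a conjecture of Webster, and shows that Koszul duality exchanges left and right cells.

## 1. Introduction

Two basic theorems about the enveloping algebra of a semisimple Lie algebra are the classification of its primitive ideals and that of its simple Harish-Chandra bimodules. This paper proves their analogues for quiver varieties. For any quiver, with loops allowed, and any integral parameter, we obtain:

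- a list of the primitive ideals, with their associated varieties and Goldie quotient rings;
- a list of the simple Harish-Chandra bimodules, with the monoidal structure of each two-sided cell;
- a Robinson–Schensted correspondence for simple modules, which determines the left and right cells of [BLPW].

Webster [W] described the integral categories $\mathcal O$ of these varieties and proposed Harish-Chandra bimodules as the next case to study. Earlier work treats the two extreme supports, or particular families:

- Finite dimensional modules are studied in [W] and by Bezrukavnikov and Losev [BL].
- Losev [Lo3] classified bimodules with full support over any conical symplectic singularity with no slice of type $E_8$.
- Linear quivers give quotients of finite W-algebras, for which see [LO]. Ideals for the Jordan quiver are found in [Lo4], and bimodules over type A Cherednik algebras in [Si].

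Let $Q$ be a quiver and $\alpha$ a dimension vector. Let $E=\operatorname{Rep}(Q,\alpha)$ and $G=\prod GL(\alpha_i)$, and let $A$ be the quantum Hamiltonian reduction of the differential operators on $E$ at a character $\chi$ of $G$. Framed quivers are included by adding the Crawley-Boevey vertex.

The symplectic leaves $S_\tau$ of the classical reduction are indexed by the types $\tau=(\beta_1,m_1;\dots;\beta_r,m_r)$ of semisimple modules over the preprojective algebra. Here the $\beta_j$ are the dimension vectors of the distinct simple summands and the $m_j$ are their multiplicities. Call $\tau$ **special** if $m_j=1$ whenever $\beta_j$ is not a vertex without loops. A special type determines:

- the group $\mathfrak S_\tau$ of permutations of $\{1,\dots,r\}$ that preserve $j\mapsto\beta_j$;
- the domain $A_\tau=\bigotimes_j A(\beta_j)$ and its skew field $D_\tau$, where $A(\beta)$ is the reduction for $\beta$ at the trivial character;
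- a finite $\mathfrak S_\tau$-set $Y_\tau$ of canonical basis vectors of weight $(m_j)$, for the graph with $-(\beta_j,\beta_k)$ edges between $j\ne k$.

The elements $b\in Y_\tau$ label the finite dimensional simple modules $\mathsf V_b$ of the slice algebra (§2.2). For a framed quiver and sufficiently positive $\chi$, the set $Y_\tau$ is the canonical basis of a weight space in an integrable highest weight module.

**Theorem A.** *The associated variety of a primitive quotient of $A$ is $\overline{S_\tau}$ for a special $\tau$. The primitive ideals $I_b$ with a given $\tau$ are indexed by $b\in Y_\tau/\mathfrak S_\tau$, and*
$$\operatorname{Frac}(A/I_b)\cong \operatorname{Mat}_{\dim \mathsf V_b}\big(D_\tau^{\mathfrak S_b}\big).$$
*The stabilizer $\mathfrak S_b$ is a product of symmetric groups, and it moves only summands with $(\beta_j,\beta_j)=0$.*

Let $\mathrm{HC}_\tau$ be the category of Harish-Chandra bimodules killed on both sides by $\bigcap_{b\in Y_\tau}I_b$, modulo those with smaller support.

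**Theorem B.** *The monoidal category $\mathrm{HC}_\tau$ is equivalent to the category of $\mathfrak S_\tau$-equivariant vector bundles on $Y_\tau\times Y_\tau$ under convolution. The simple Harish-Chandra bimodules over $A$ are indexed by a special type $\tau$, an orbit in $Y_\tau\times Y_\tau$, and an irreducible representation of its stabilizer.*

Two simple modules lie in the same **left cell** if they have the same annihilator. They lie in the same **right cell** if each is a subquotient of the tensor product of a Harish-Chandra bimodule with the other.

**Theorem C.** *The simple $A$-modules whose annihilator has type $\tau$ correspond to $\mathfrak S_\tau$-orbits of triples $(b,N,\rho)$. Here $b\in Y_\tau$, $N$ is a faithful simple $A_\tau$-module, and $\rho$ is an irreducible representation of the stabilizer of $(b,N)$, twisted by the Mackey cocycle of $N$. Left cells are given by $\tau$ and the orbit of $b$. Right cells are given by $\tau$ and the orbit of $N$.*

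Now let $Q$ be a framed cycle of length $e\geq2$ and level $\ell\geq 2$, and consider the categories $\mathcal O$ of [W, §5.2]. The **depth** of a simple object is the number of summands of dimension $\delta$ in the type of its annihilator.

**Theorem D.** *Two simples in such a category lie in the same left cell if and only if they have the same depth and the same string parametrization for $\widehat{\mathfrak{sl}}_e$. They lie in the same right cell if and only if they have the same depth and the same string parametrization for $\widehat{\mathfrak{sl}}_\ell$. In particular, Koszul duality exchanges left and right cells.*

This is the conjecture of [W, §5.3] with two changes: the depth must be added, and the two Lie algebras change places.

The main step is to link every primitive quotient of $A$ to one of the algebras $A_\tau$ by a Harish-Chandra bimodule. We construct it by hyperbolic restriction. Since quotient rings are simple Artinian, any nonzero link gives a Morita equivalence, so we only need to know that some restriction does not vanish. The use of slices and monoidal categories follows Losev and Ostrik [LO], and the Goldie rank in Theorem A generalizes Premet's formula for $\mathfrak{gl}_n$ [Pr]. We do not treat non-integral parameters or inclusions between primitive ideals.

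## 2. Reductions and slices

### 2.1. Quiver varieties

Let $V=T^*E$, let $\mu$ be the moment map, and put $R=\mathbb C[\mu^{-1}(0)]^G$ and $\mathfrak N=\operatorname{Spec}R$. Write $(\,,)$ for the Cartan form and $p(\beta)=1-\frac12(\beta,\beta)$. Let $\Sigma$ be the set of dimension vectors of simple preprojective modules.

For $\beta\in\Sigma$ the moment map is flat, and its zero fiber is reduced and irreducible. The variety $\mathfrak N(\beta)$ is a conical symplectic singularity of dimension $2p(\beta)$, and its smooth points are the simple modules [CB1, CB2, BS]. The algebra $A(\beta)$ quantizes it. We have $p(\beta)=0$ only when $\beta$ is a vertex without loops.

For special $\tau$, let $X_\tau=\prod\mathfrak N(\beta_j)$. Direct sum is a finite map $X_\tau\to\overline{S_\tau}$. Over $S=S_\tau$ it is a Galois cover $\tilde S\to S$ with group $\mathfrak S_\tau$, and $X_\tau\setminus\tilde S$ has codimension at least 2.

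Let $\mathfrak D$ be the ring of differential operators on $E$, with the Bernstein filtration. Equivariant modules are strongly equivariant unless we say otherwise. For a representation $U$ of $G$, put $F^U=\operatorname{Hom}_G(U,F)$ and $P_U=\mathfrak D\otimes_{U(\mathfrak g)}U$. Then $A=P_\chi^\chi$, and $A$ acts on $P_\chi$ on the right. A subscript $\hbar$ denotes a Rees module.

### 2.2. Slices

Fix a semisimple $x\in\mu^{-1}(0)$ of type $\tau$. Its stabilizer is $H=\prod GL(m_j)$. The **slice quiver** has $-(\beta_j,\beta_k)$ edges between $j\neq k$ and $p(\beta_j)$ loops at $j$. Let $\underline E$ be the space of its representations of dimension $m=(m_j)$ with traceless loops. Then
$$V\cong T^*(\mathfrak g/\mathfrak h)\oplus T_xS\oplus T^*\underline E$$
as $H$-modules [CB2]. It follows that $\det\underline E/\det E$ is the square of a character of $H$. Let $\underline U$ be the twist of $U|_H$ by this character.

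The **slice algebra** $\underline A$ is the reduction for $(H,\underline E)$ at $\underline\chi$. Its parameter is again integral. Let $\mathbb A$ be the formal Weyl algebra of $T_xS$ over $\mathbb C[[\hbar]]$.

The quantum slice theorem identifies the completion of $\mathfrak D_\hbar$ along $Gx$ with completed differential operators on a homogeneous bundle over $G/H$. We use it in the following form.

**Proposition 2.1** ([Lo1, §6.5], [BL, §3.3]). *Completion of Rees modules along $Gx$ gives an exact functor $F\mapsto F^\wedge$ to $H$-equivariant modules over the completion of $\mathbb A\otimes\mathfrak D(\underline E)_\hbar$, with these properties.*

1. *It takes $P_U$ to the completion of $\mathbb A\otimes P_{\underline U,\hbar}$.*
2. *The completion of $F^U_\hbar$ at $x\in\mathfrak N$ is $(F^\wedge)^{\underline U}$.*
3. *In suitable $H$-equivariant Darboux coordinates, the completion of $F_\hbar$ at the point $x\in V$ is $\mathbb C[[\mathfrak g/\mathfrak h,\hbar]]\,\widehat\otimes\,F^\wedge$.*

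The completion of an ideal $I\subset A$ comes from an ideal $I_\dagger\subset\underline A$ [BL, §3.3]. If $\overline S$ is a component of the support of $A/I$, then $I_\dagger$ is proper and has finite codimension.

**Proposition 2.2** ([Lo2, Theorem 1.3 and §3.2]). *The algebras $A$ and $A_\tau$ have finite length as bimodules over themselves. Every proper ideal of finite codimension in $\underline A$ contains $J_\dagger$ for some ideal $J$ with $\operatorname{supp}A/J=\overline S$.*

The second statement requires the leaves to have finite algebraic fundamental groups. This holds by Namikawa's theorem, quoted in [Lo2]. Indeed, each leaf has a finite étale cover by an open subset of a product of varieties $\mathfrak N(\beta)$, whose complement has codimension at least 2.

A finitely generated equivariant $\mathfrak D(\underline E)$-module is **nilpotent** if its isotypic components are finite dimensional. Equivalently, its singular support lies in the nullcone. Such modules are holonomic. When $\tau$ is special, $\underline E$ is the representation space of a quiver without loops.

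**Proposition 2.3** ([W, §4.3]). *For a quiver without loops, the simple nilpotent modules are Lusztig's sheaves $F_b$, indexed by the canonical basis vectors $b$ of weight $m$.*

The proof in [W] quotes an unpublished theorem of Baranovsky and Ginzburg. It needs only that the number of simples supported on the core of a quiver variety is at most the middle Betti number. This bound also follows from [ES]: characters of finite dimensional simples are linearly independent, and for Zariski generic $\chi$ the dimension of $HH_0$ is at most that Betti number, by semicontinuity from the smooth affine deformation.

For special $\tau$ we define
$$\mathsf V_b=F_b^{\underline\chi},\qquad Y_\tau=\{b\mid \mathsf V_b\ne0\}.$$
The $\mathsf V_b$ with $b\in Y_\tau$ are the finite dimensional simple $\underline A$-modules. The group $\mathfrak S_\tau$ acts on the canonical basis by diagram automorphisms.

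Suppose $Q$ is framed and $\chi$ is sufficiently positive. Then $b\in Y_\tau$ exactly when the singular support of $F_b$ has a stable point. This means that $b$ survives in the integrable module whose highest weight is given by the framed summand [W, §5.1].

### 2.3. Harish-Chandra bimodules

Let $\mathcal A$ and $\mathcal A'$ each be a quotient of $A$ or an algebra $A_\tau$. These algebras are compatibly $\mathbb Z/2$-graded, so $\mathcal A_\hbar/\hbar^2=(\operatorname{gr}\mathcal A)[\hbar]/\hbar^2$. Moreover $\operatorname{gr}\mathcal A$ is a finite Poisson $R$-algebra.

An $(\mathcal A,\mathcal A')$-bimodule $M$ is **Harish-Chandra** (HC) if it has a good filtration for which the two actions of $R$ on $M_\hbar/\hbar^2$ agree. For $A$ this is the usual notion. For $A_\tau$ it is weaker than the usual one.

As usual, subquotients, tensor products and one-sided Homs of HC bimodules are HC. The support of $M$ in $\mathfrak N$ is a union of leaves, and it equals the support of the quotient by either annihilator.

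Fix $S$, and call a bimodule **small** if it is supported in $\overline S\setminus S$. Suppose that $\mathcal A$ and $\mathcal A'$ are prime with support $\overline S$, and let $\mathcal Q,\mathcal Q'$ be their quotient rings. Their proper quotients are small. So the left torsion and the right torsion of $M$ both equal its largest small sub-bimodule, and $\mathcal Q\otimes M=M\otimes\mathcal Q'$.

Sub-bimodules of $\mathcal Q\otimes M$ come from sub-bimodules of $M$. Thus HC bimodules modulo small ones form a full subcategory of $(\mathcal Q,\mathcal Q')$-bimodules, closed under subquotients. We call its objects HC as well.

Finally, let $M$ be any HC bimodule supported in $\overline S$, and complete it at $x$. The completion of $A_{\tau,\hbar}$ is a product of copies of $\mathbb A$, one for each point of $\tilde S$ over $x$. We choose their Darboux generators to agree modulo $\hbar^2$ with those of the factor $\mathbb A$ in $A_\hbar^\wedge$. For these generators $u$, the commuting operators $\hbar^{-2}[u,-]$ split off a tensor factor $\mathbb A$ from the completion of $M_\hbar$, as in [BL, §3.3].

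Inverting $\hbar$ in the other factor gives a finite dimensional space $\underline M$ over $\mathbb K=\mathbb C((\hbar))$. This **slice functor** is exact, respects tensor products and kills exactly the small bimodules. It sends $A/I$ to $(\underline A/I_\dagger)\otimes\mathbb K$, and $A_\tau$ to the functions on the fiber of $\tilde S$ over $x$. The numbering of the summands of $x$ picks out a point $\tilde x$ of this fiber, with idempotent $1_{\tilde x}$.

## 3. Hyperbolic restriction

### 3.1. The functor

Let $\xi$ be a cocharacter of $G$. The linear generators of $\mathfrak D$ of positive weight span a commutative subspace $V^*_+$. For an equivariant module $F$, let
$$K_\xi F=\operatorname{Hom}(\textstyle\bigwedge^\bullet V_+^*,F)$$
be the Koszul complex. Up to shift, this is the hyperbolic restriction of $F$ to $E^\xi$. After a twist by a character, which we suppress, its cohomology is $G^\xi$-equivariant. The functor is unchanged by partial Fourier transforms, and $K_{\xi'}K_\xi=K_{k\xi+\xi'}$ for $k\gg0$.

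**Lemma 3.1.** *If $F$ is finitely generated, or nilpotent, then so is $H^jK_\xi F$. Suppose that $F$ also has a right action of $\mathcal A'$, and that the two actions of $\mathbb C[V]^G$ on $F_\hbar/\hbar^2$ agree. Then the same holds for $H^jK_\xi F$, where invariants act on the left through restriction to $V^\xi$.*

*Proof.* Since $\xi$ acts trivially on $E^\xi$, the cohomology lies in a single $\xi$-weight. The Koszul cohomology of $\operatorname{gr}F$ is finitely generated over $\mathbb C[V]/(V_+^*)$. So each of its weight spaces is finitely generated over $\mathbb C[V^\xi]$.

For $f\in\mathbb C[V]^G$, the difference $f-f|_{V^\xi}$ lies in $(V_+^*)$. It is therefore null-homotopic on $K_\xi F_\hbar/\hbar^2$. The remaining claims follow, since $H^j(K_\xi F_\hbar)/\hbar^2$ embeds in $H^j(K_\xi F_\hbar/\hbar^2)$. ∎

Let $\tau$ be special and let $T\subset H$ be the diagonal torus. A cocharacter $\xi$ of $T$ is **admissible** if $H^\xi=T$, $\underline E^\xi=0$, and summands of $x$ with equal weights have equal dimension vectors. It is **regular** if its weights are all distinct. A regular $\xi$ is admissible, and the reduction for $(G^\xi,E^\xi)$ at the trivial character is then $A_\tau$.

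For admissible $\xi$, put
$$\operatorname{Res}^j_\xi F=(H^{j+d}K_\xi F)^{G^\xi},\qquad d=\dim(\mathfrak g/\mathfrak h)_{\xi>0}.$$

**Lemma 3.2.** *Suppose that, after inverting $\hbar$, the module $F^\wedge$ is the completion of $\mathbb A\otimes\underline F_\hbar$ for a nilpotent $\underline F$. Then the completion of $\operatorname{Res}^j_\xi F$ at $x$ has rank $\dim H^jK_\xi\underline F$ over $\mathbb A$. The same holds for the summands cut out by $1_{\tilde x}$, when $F$ has a right action of $A_\tau$ as in Lemma 3.1.*

*Proof.* In each $\xi$-weight, the cohomology of $K_\xi F_\hbar$ commutes with completion at the point $x$. It suffices to check this modulo $\hbar$. There it holds for every finitely generated graded module over $\mathbb C[V]/(V_+^*)$.

The completed complex computes Ext from the quotient of the completed Weyl algebra by the left ideal generated by all elements of positive weight. We may therefore compute it in the coordinates of Proposition 2.1(3). Modulo $\hbar$-torsion, the factor $\mathbb C[[\mathfrak g/\mathfrak h,\hbar]]$ contributes $\mathbb C[[\mathfrak g^\xi/\mathfrak t,\hbar]]$ in degree $d$. The factor $\mathbb A$ is unchanged, and the last factor contributes $K_\xi\underline F$.

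Now apply Proposition 2.1 to $G^\xi$. The stabilizer is $T$ and the slice representation is zero. The character $\det E^\xi$ is trivial on $T$ by admissibility. So taking $G^\xi$-invariants just removes the first factor. ∎

### 3.2. Non-vanishing

In this subsection, $\underline E$ is the space of representations with traceless loops of an arbitrary quiver, and $H=\prod GL(m_j)$.

The idea of the next lemma is that reversing the stability condition shifts a compactly supported module in homological degree. It comes from [BL]. The induction on weights is of the kind used in [SV].

**Lemma 3.3.** *Let $F$ be a bounded complex of weakly equivariant $\mathfrak D(\underline E)$-modules with nonzero nilpotent cohomology. If $K_\xi F$ is acyclic for every non-scalar $\xi$, then $\dim\underline E<\dim H$.*

*Proof.* We may assume that the terms of $F$ are finitely generated and that scalars act trivially on them. Let $Z=\bigoplus_j\operatorname{Hom}(\mathbb C^{m_j},\mathbb C^{m_j})$, with $H$ acting on the sources only, and let $V'=T^*\underline E\times Z$. Call a point of $V'$ stable if its $Z$-component kills no nonzero subrepresentation. The quotient $\mathcal X$ of the stable locus is smooth and projective over $T^*\underline E/\!/H$, with ample bundle given by $\det$.

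We regard $\mathbb C[Z]$ as commutative. The Rees module of $F\otimes\mathbb C[Z]$ microlocalizes, and gives a complex of sheaves $\mathcal F^U$ on $\mathcal X$ for each $U$. There is a restriction map
$$\big(F\otimes R\Gamma(Z\setminus0,\mathcal O)\big)^U\otimes\mathbb K\longrightarrow R\Gamma(\mathcal X,\mathcal F^U)[\hbar^{-1}].\tag{1}$$
We claim that it is always a quasi-isomorphism.

First suppose that all entries of the highest weight of $U$ are large. Then $H^{>0}(Z\setminus0,\mathcal O)$ does not contribute, by considering the central character. Each Kirwan–Ness cocharacter is the projection of $(1,\dots,1)$ to a subspace cut out by equations $\xi_a=\xi_b$ and $\xi_a=0$. So it has entries 0 and 1. The local cohomology of a coherent sheaf along the corresponding stratum has $\xi$-weights bounded above [HL, §3], and so it does not contribute either. Thus (1) is a quasi-isomorphism for such $U$, already modulo $\hbar$.

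For any weight $\lambda$, let $c(\lambda)$ be the cone of (1), with $(-)^U$ replaced by $R\operatorname{Hom}_B(\mathbb C_\lambda,-)$ for the upper triangular Borel $B$. By Borel–Weil–Bott, the vanishing of $c(\lambda)$ depends only on the Weyl orbit of $\lambda+\rho$. We have shown that it vanishes if all entries of $\lambda+\rho$ are at least some constant $C$.

For a general $\lambda$, arrange the entries of $\lambda+\rho$ increasingly at each vertex. Sort all the entries together, and call those before the first gap larger than $\dim V'$ the low entries. If there is no such gap, all entries are low. Let $\xi$ be 1 on the low entries and 0 on the others. Then $\xi$ is dominant, so the Koszul complex of $V'^*_+$ is $B$-equivariant.

This Koszul complex is acyclic on the right side of (1), because $V'^*_+$ has no common zero on the stable locus. It is acyclic on the left side too. This follows from the hypothesis if $\xi$ is not scalar, and from the removal of $0\in Z$ if it is. Hence $c(\lambda)=0$ provided that $c(\lambda')=0$ whenever $\lambda'-\lambda$ is a nonempty sum of weights occurring in $\bigwedge V'^*_+$.

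In passing to $\lambda'$, the low entries weakly increase, and one of them increases strictly. The other entries remain above all the old low entries. So the sorted list increases lexicographically. As long as the least entry is below $C$, the low entries lie in a fixed bounded interval. The induction therefore terminates, and the claim follows.

Let $t$ be the top degree in which $F$ has cohomology. The left side of (1) vanishes above degree $t+\dim Z-1$. Each nonzero cohomology module of $F$ gives a sheaf on $\mathcal X$ with projective support of dimension
$$n=\dim\underline E+\dim Z-\dim H.$$
Take $U=\det^{-k}$ with $k\gg0$. For the reduction modulo $\hbar$ of the top sheaf, $h^n$ grows like $k^n$, while $h^{n-1}=O(k^{n-1})$. So the right side of (1) is nonzero in degree $t+n$. Thus $n\le\dim Z-1$. ∎

**Proposition 3.4.** *Let $F\neq0$ be a nilpotent module. Then $m_j\le1$ at every vertex with a loop, and $K_\xi F$ is not acyclic for some regular $\xi$.*

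*Proof.* Among the $\xi$ for which $F'=K_\xi F$ is not acyclic, choose one with the most eigenspaces. We call these eigenspaces blocks. A Weyl algebra has no finite dimensional modules, so $\underline E^\xi$ has no trivial $H^\xi$-summand. It is therefore the sum of the traceless representation spaces of the blocks. It suffices to show that every block has total dimension 1.

Suppose that some block does not. Let $n_j$ be its dimension at $j$, let $g_j$ be the number of loops at $j$, and let $s_j$ be the sum of the neighboring dimensions in the block, counted over edges. We consider only vertices with $n_j>0$. By maximality, every non-scalar cocharacter of this block kills $F'$.

*If $g_j=0$ or $n_j=1$, then $s_j\geq2n_j$.* Write $n=n_j$ and $s=s_j$, and suppose $s<2n$. After Fourier transform, $GL(n)$ acts only on a summand $\operatorname{Hom}(\mathbb C^n,\mathbb C^s)$. The cocharacters $\pm(0,\dots,0,1)$ give two functors: $!$-restriction to the locus where the last column vanishes, and pushforward along the last column. Both kill $F'$.

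By the first vanishing and equivariance, $F'$ is the $*$-extension of a nonzero complex on the locus of injective maps. That complex descends to the product of $\operatorname{Gr}(n,s)$ with the remaining summands. By the second vanishing, its Radon transform to $\operatorname{Gr}(n-1,s)$ is zero.

The composite of this transform with its adjoint has as kernel the pushforward from the smooth variety of triples $W_{n-1}\subset W_n\cap W'_n$. This variety has dimension $\dim\operatorname{Gr}(n,s)+s-1$, and its fiber over the diagonal is $\mathbb P^{n-1}$. Since $2(n-1)\ge s-1$, the decomposition theorem shows that a shift of the identity functor is a summand of the composite. This is a contradiction.

*If $g_j=1$ and $n_j\geq2$, then $s_j>0$.* Otherwise, taking an isotypic component for the other vertices gives a nonzero nilpotent $GL_n$-equivariant module on $\mathfrak{sl}_n$. A simple constituent is supported on the nilpotent cone, so it is the IC module of an orbit with trivial local system. By Springer theory its Fourier transform has full support. But the Fourier transform is nilpotent too, which is a contradiction.

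For our block, the dimension of the representation space minus that of the group is
$$\sum_j\Big(\tfrac12n_js_j+g_j(n_j^2-1)-n_j^2\Big).$$
By the two claims, every term is non-negative. This contradicts Lemma 3.3, applied to a nonzero isotypic component of $F'$ for the other blocks. ∎

## 4. Bimodules with full support

We use the following theorem of Losev [Lo3]. Let $\mathcal A$ quantize a conical symplectic singularity $X$, and consider its Harish-Chandra bimodules in the usual sense, modulo those with smaller support. Taking the monodromy of the flat bundle $\operatorname{gr}B|_{X^{\mathrm{reg}}}$ identifies this monoidal category with $\operatorname{Rep}\bar\Gamma$, for a finite quotient $\bar\Gamma$ of $\pi_1(X^{\mathrm{reg}})$. This much holds with no restriction on the slices.

### 4.1. Kleinian singularities

Outside type $E_8$, the next lemma is contained in [Lo3].

**Lemma 4.1.** *Let $Q$ be affine and $\alpha=\delta$, so that $\mathfrak N=\mathbb C^2/\Gamma$. For every integral $\chi$ with $\chi\cdot\delta=0$, the group $\bar\Gamma$ is trivial.*

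*Proof.* The bimodule $P_\chi^{\chi'}$ has rank 1, so conjugation by it shows that the category does not depend on $\chi$. By [Ho], we may choose $\chi$ so that $A=\mathbf e\mathcal H\mathbf e$. Here $\mathbf e$ is the averaging idempotent, and $\mathcal H$ is the deformation of $\mathbb C[x,y]\rtimes\Gamma$ from [CBH] with parameter 1 at the extending vertex and 0 elsewhere.

Each nontrivial irreducible representation of $\Gamma$ is then an $\mathcal H$-module on which $x$ and $y$ act by zero. Taking the trace of $[x,y]$ shows that $\mathbf e$ kills every finite dimensional $\mathcal H$-module. So $A$ has no finite dimensional modules, and its HC bimodules $B_\pi$ form the category $\operatorname{Rep}\bar\Gamma$ itself. They are therefore projective, and $\operatorname{Hom}_A(B_\pi,B_{\pi'})=B_{\pi^*\otimes\pi'}$.

Filter $B_\pi$ so that $\operatorname{gr}B_\pi$ agrees with $(\mathbb C[x,y]\otimes\pi)^\Gamma$ away from the origin. Any two such filtrations agree in large degree. Indeed, away from the origin the leading term of the identity map between them is flat, and so has degree 0. Thus the Hilbert series $h_\pi(t)$ is well defined and additive in $\pi$, modulo $(1-t)\mathbb Z[t^{\pm1}]$.

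Let $\Pi_\pi=\mathcal H\mathbf e\otimes_AB_\pi$. The class of $\operatorname{gr}\Pi_\pi$ in $R(\Gamma)[t^{\pm1}]$ has the form
$$a_\pi(t)=\pi-(1-t\,\mathbb C^2+t^2)\,\psi_\pi(t).$$
The module $\Pi_\pi$ is projective and has no maps to the finite dimensional modules above. Hence $a_\pi(1)=\dim\pi$. Taking determinants gives $\det\pi=1$ for all $\pi$, so $\bar\Gamma$ is perfect. If it is nontrivial, then $\Gamma$ is binary icosahedral and $\bar\Gamma$ maps onto $A_5$.

The graded Euler form of $\mathbb C[x,y]\rtimes\Gamma$ is
$$\langle a,a'\rangle=\frac1{|\Gamma|}\sum_g\frac{a(g^{-1};t^{-1})\,a'(g;t)}{\det(1-tg)}.$$
Compute $\operatorname{Hom}(\Pi_\pi,\Pi_{\pi'})$ from a filtered projective resolution. The higher cohomology of the resulting complex is zero, and that of its associated graded is finite dimensional. So the filtered pieces of large degree have no higher cohomology, and
$$h_{\pi^*\otimes\pi'}\equiv\langle a_\pi,a_{\pi'}\rangle\mod (1-t)\mathbb Z[t^{\pm1}].$$

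Apply this to the virtual representation $\pi=\pi'=\mathbb C[A_5]-60$. Every value $a_\pi(g;t)$ vanishes at $t=1$, and $a_\pi(1;t)$ vanishes to second order. So $h_{\pi\otimes\pi}(1)=0$. Since $\pi\otimes\pi=-60\pi$, we get $h_\pi(1)=0$.

On the other hand, $h_\pi$ differs from $\langle1,\pi\rangle$ by an integral Laurent polynomial. Summing over the elements of orders $4,3,6,5,10$ gives
$$h_\pi(1)\equiv-\frac12\sum_{g\neq\pm1}\frac1{2-\operatorname{tr}g}=-\frac12\Big(15+\frac{20}3+20+12+36\Big)=-\frac{269}6\pmod{\mathbb Z}.$$
This is a contradiction. ∎

### 4.2. The algebras $A_\tau$

Fix a special $\tau$, and write $D=D_\tau$ and $\mathfrak S=\mathfrak S_\tau$. Let $D_\sigma$ be the regular bimodule twisted by $\sigma\in\mathfrak S$.

**Proposition 4.2.** *Every HC $(D,D)$-bimodule is a direct sum of bimodules $D_\sigma$. These are pairwise non-isomorphic, and $\operatorname{End}(D_\sigma)=\mathbb C$.*

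*Proof.* Let $B$ be an HC bimodule over $A_\tau$. Over $S$, the sheaf $\operatorname{gr}B$ lives on $\tilde S\times_S\tilde S$, which is the disjoint union of the graphs of the $\sigma$. So the microlocalization of $B_\hbar$ splits as $\bigoplus\mathcal B_\sigma$.

Twist $\mathcal B_\sigma$ by $\sigma^{-1}$. The two actions of $\mathcal O_{\tilde S}$ on $\mathcal B_\sigma/\hbar^2$ then agree, because $\tilde S\to S$ is étale. Thus $\mathcal B_\sigma/\hbar$ is a flat vector bundle. Its sections are finitely generated, since $X_\tau\setminus\tilde S$ has codimension at least 2. The $\mathbb C^*$-finite sections of $\mathcal B_\sigma$ therefore give a Harish-Chandra bimodule in the usual sense. Modulo small bimodules, $B$ is the sum of the twists of these.

By Losev's theorem, it remains to show that a usual Harish-Chandra bimodule has trivial monodromy. At a leaf of codimension 2 in $\mathfrak N(\beta)$, the slice is an affine quiver with dimension vector $\delta$ [BS, Theorem 1.20]. Its parameter is integral. So the monodromy near such a leaf is trivial, by Lemma 4.1. We show that loops near these leaves normally generate $\pi_1(\mathfrak N(\beta)^{\mathrm{reg}})$.

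Let $W=\mu^{-1}(0)$ for the dimension vector $\beta$. It is irreducible of dimension $\dim E+p(\beta)$. Its fiber over $y\in E$ is a vector space of dimension $p(\beta)-1+\dim\operatorname{End}(y)$. So the locus where $\operatorname{End}(y)\ne\mathbb C$ has codimension at least 2 in $E$. The part $W^\circ$ of $W$ over its complement is a vector bundle, and hence is smooth and simply connected.

The fundamental group of the simple locus of $W^\circ$ maps onto $\pi_1(\mathfrak N(\beta)^{\mathrm{reg}})$. It is normally generated by loops around the divisors of non-simple points. By [CB2, Corollary 6.4], the preimage in $W$ of a leaf of codimension $2c$ has codimension at least $c$. So each such divisor lies generically over a leaf of codimension 2. ∎

## 5. Quiver varieties: the classification

### 5.1. Morita equivalences

**Proposition 5.1.** *Let $I\subset A$ be prime. Then $\operatorname{supp}A/I=\overline{S_\tau}$ for a special $\tau$, and there is an HC $(A/I,A_\tau)$-bimodule that is not small.*

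*Proof.* Let $S_\tau$ be a leaf of largest dimension in the support, and let $F=P_\chi/P_\chi I$. On the slice, $F$ gives the module $\underline F=P_{\underline\chi}/P_{\underline\chi}I_\dagger$, which is nonzero and nilpotent. By Proposition 3.4, $\tau$ is special, and $H^jK_\xi\underline F\ne0$ for some $j$ and some regular $\xi$.

By Lemmas 3.1 and 3.2, $\operatorname{Res}^j_\xi F$ is an HC $(A_\tau,A/I)$-bimodule with support $\overline{S_\tau}$. Proper quotients of $A/I$ have smaller Gelfand–Kirillov dimension. So $A/I$ acts faithfully and has the same support. Now apply $\operatorname{Hom}_{A_\tau}(-,A_\tau)$. ∎

Fix a special $\tau$. For a prime $I$ with support $\overline S$, let $\mathcal Q_I=\operatorname{Frac}(A/I)$. Let $\mathscr M$ be the set of classes of simple HC $(\mathcal Q_I,D)$-bimodules, for all such $I$. The group $\mathfrak S$ acts on $\mathscr M$: the bimodule ${}^\sigma\!M$ is $M$ with its right action twisted by $\sigma^{-1}$.

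**Proposition 5.2.** *The rule $\underline M1_{\tilde x}\cong\mathsf V_{b(M)}\otimes\mathbb K$ defines a bijection $\mathscr M\to Y_\tau$. The orbits in $\mathscr M$ correspond to the primes $I$. If $M$ has stabilizer $\mathfrak S_M$, then $M$ is a Morita equivalence between $\mathcal Q_I$ and a crossed product $D*_c\mathfrak S_M$, for a class $c\in H^2(\mathfrak S_M,\mathbb C^*)$.*

*Proof.* Let $\mathcal E=\operatorname{End}_{\mathcal Q_I}(M)^{\mathrm{op}}$. This is an HC $(D,D)$-bimodule, so it is a sum of bimodules $D_\sigma$. By adjunction, the multiplicity spaces are the spaces of maps from twists of $M$ to $M$. By Schur's lemma they have dimension 1 for $\sigma\in\mathfrak S_M$ and 0 otherwise. Hence $\mathcal E=D*_c\mathfrak S_M$.

Since $\mathcal Q_I$ is simple Artinian, $M$ is a Morita equivalence between $\mathcal Q_I$ and $\mathcal E$. Its inverse $M^\vee=\operatorname{Hom}_{\mathcal Q_I}(M,\mathcal Q_I)$ is HC. The simple HC $(\mathcal E,D)$-bimodules are the twists of $\mathcal E$. So the elements of $\mathscr M$ over $I$ form a single orbit, and this orbit exists by Proposition 5.1.

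Apply the slice functor to the surjective pairings $M\otimes_DM^\vee\to\mathcal Q_I$ and $M^\vee\otimes M\to\mathcal E$. We find that $\underline M$ is a Morita equivalence between $(\underline A/I_\dagger)\otimes\mathbb K$ and $\underline{\mathcal E}$. The group $\mathfrak S_M$ acts freely on the fiber over $x$, so $\underline{\mathcal E}$ is a product of matrix algebras, one for each orbit. Thus the twists of $M$ correspond bijectively to the simple $\underline A/I_\dagger$-modules.

If $I\neq I'$, then $A/(I+I')$ is small, so $I_\dagger$ and $I'_\dagger$ kill no common simple. Finally, each $\mathsf V_b$ is killed by $J_\dagger$ for some $J$ as in Proposition 2.2. It is then killed by $I_\dagger$ for a minimal prime $I$ over $J$, and this prime has support $\overline S$. ∎

### 5.2. The group action and the cocycle

It remains to identify the action of $\mathfrak S$ and the class $c$. We read both from Lusztig's bilinear form.

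For a regular $\xi$, let $\theta_\xi$ be the product of the Chevalley generators $\theta_j$ of the slice quiver, in the order given by $\xi$. The $T$-equivariant version of $K_\xi F_b$ computes Ext from the corresponding Lusztig complex to $F_b$. This is free over $H_T^*(\mathrm{pt})$, with Poincaré series $(\theta_\xi,b)$ [Lu, VV]. Hence, up to a power of $q$ that does not depend on $\xi$ or $b$,
$$\sum_jq^j\dim H^jK_\xi F_b=(1-q^2)^{\dim T}\,(\theta_\xi,b).\tag{2}$$
The form is non-degenerate and $\mathfrak S$-invariant, and $(b,b)\in1+q\mathbb Z[[q]]$.

Represent $M\in\mathscr M$ by a torsion-free $(A,A_\tau)$-bimodule. Let $F(M)$ be the quotient of $P_\chi\otimes_AM$ by its largest equivariant submodule with zero $\chi$-component. Then $F(M)^U$ is the image of
$$P_\chi^U\otimes_AM\to\operatorname{Hom}_A(P_U^\chi,M).$$
This description commutes with completion. On the slice, the same construction turns $\mathsf V_b$ into $F_b$. So Lemma 3.2 applies to $F(M)$ and $1_{\tilde x}$, with $\underline F=F_{b(M)}$.

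**Proposition 5.3.** *The bijection $\mathscr M\to Y_\tau$ is $\mathfrak S$-equivariant.*

*Proof.* For regular $\xi$, the bimodule $\operatorname{Res}_\xi^jF(M)$ over $A_\tau$ is HC. By Lemma 3.2 and Proposition 4.2, the untwisted bimodule $D$ occurs in it with multiplicity $\dim H^jK_\xi F_{b(M)}$.

An element of $G$ that permutes the underlying spaces of the summands by $\sigma$ conjugates $\xi$ to $\sigma\xi$. It identifies $\operatorname{Res}^j_{\sigma\xi}F({}^\sigma\!M)$ with the conjugate of $\operatorname{Res}^j_\xi F(M)$ by $\sigma$. Conjugation does not change the multiplicity of $D$. By (2), we get $(\sigma\theta_\xi,b({}^\sigma\!M))=(\theta_\xi,b(M))$ for all $\xi$. Hence $b({}^\sigma\!M)=\sigma b(M)$. ∎

We next describe the basis vectors fixed by a subgroup $\Gamma\subset\mathfrak S$, following Lusztig's treatment of diagram automorphisms. Let $\varepsilon_j(b)$ be the largest $k$ such that $b$ is a left multiple of $\theta_j^k$. If $b\neq1$, then $k=\varepsilon_j(b)>0$ for some $j$. By [Lu, 14.3.2], there is a unique basis vector $b'$ with $\varepsilon_j(b')=0$ and
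$$\theta_j^{(k)}b'=b+(\text{terms with }\varepsilon_j>k).\tag{3}$$

Suppose that $\Gamma$ fixes $b$, whose weight is at most $m$, and let $O$ be the orbit of $j$. If $O=\{j\}$, then $\Gamma$ fixes $b'$.

Otherwise each vertex of $O$ has dimension 1 and $\varepsilon=1$. No two of these vertices are adjacent. If they were, the two conjugate coordinates of an edge between them would both vanish on the singular support of $F_b$, which is coisotropic. Applying (3) at each vertex of $O$ gives
$$b=\theta_Ob'',\qquad\theta_O=\prod_{i\in O}\theta_i,\tag{4}$$
where $b''$ is again a fixed basis vector.

By induction on the weight, $b$ is fixed by every permutation that preserves the orbits of $\Gamma$. So $\mathfrak S_b$ is a product of symmetric groups. Two copies of $\beta$ are non-adjacent exactly when $(\beta,\beta)=0$. This proves the last sentence of Theorem A.

**Proposition 5.4.** *The class $c$ of Proposition 5.2 is trivial.*

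*Proof.* Let $b=b(M)$. Suppose that $c$ is nontrivial on a Sylow $l$-subgroup $\Gamma\subset\mathfrak S_b$. A finite central extension of $\Gamma$ acts on $M$, linearly for $\mathcal Q_I$ and semilinearly for $D$. By summing translates, we may choose an invariant $(A,A_\tau)$-bimodule representing $M$, with an invariant good filtration.

Let $\xi$ be admissible and $\Gamma$-invariant, and let $\mathfrak N^\xi$ be the classical reduction for $(G^\xi,E^\xi)$. Then $\operatorname{gr}\operatorname{Res}^j_\xi F(M)$ is a coherent sheaf on $\mathfrak N^\xi\times X_\tau$. It is $c$-twisted equivariant for the action of $\Gamma$ on the second factor.

The direct sum map $X_\tau\to\mathfrak N^\xi$ is $\Gamma$-invariant. So the sections supported on its graph form a twisted equivariant sheaf on $X_\tau$. Its rank is $\dim H^jK_\xi F_b$, by Lemma 3.2.

The group $\Gamma$ fixes a smooth point of $X_\tau$, namely one where the permuted summands are equal and simple. The rank is the Euler characteristic of the derived fiber at this point. Each homology group of that fiber is a projective representation of $\Gamma$ with nontrivial cocycle, so its dimension is divisible by $l$. Hence $l$ divides $\dim H^jK_\xi F_b$ for all $j$.

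Since $\underline E^\xi=0$, we can perturb $\xi$ to a regular cocharacter without changing $K_\xi F_b$. Quantum integers are units in $\mathbb Z((q))$. So (2) shows that $(u,b)\equiv0\pmod l$ for every monomial $u$ in the following elements: the $\theta_j^{(k)}$ for fixed vertices $j$, and the $\theta_O$ for orbits $O$ containing no edge.

Consider the $\Gamma$-invariants in the integral quantum group, in weights at most $m$. Take their quotient by the ideal spanned by multiples of $l$ and traces from proper subgroups. The fixed canonical basis vectors form a basis of this quotient. By (3), (4) and descending induction on $\varepsilon_j$, the monomials $u$ span it. The functional $(-,b)$ modulo $l$ factors through the quotient, because $b$ is fixed. Thus $(b,b)\equiv0\pmod l$, which is false. ∎

### 5.3. Proofs of the main theorems

*Proof of Theorem A.* Propositions 5.1–5.3 classify the prime ideals. There are finitely many, and $A$ is Jacobson, so all of them are primitive.

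The ring $\mathcal Q_{I_b}$ is the endomorphism ring of $M$ over $D\rtimes\mathfrak S_b$. The latter ring is simple Artinian. Its simple module is $D$, with endomorphism ring $D^{\mathfrak S_b}$. The dimension of $M$ over $D$ is $\dim\mathsf V_b$, so the formula follows. ∎

*Proof of Theorem B.* By Proposition 4.2, the HC $(D,D)$-bimodules form the monoidal category of $\mathfrak S$-graded vector spaces. By Propositions 5.2–5.4, the HC $(\mathcal Q_{I_b},\mathcal Q_{I_{b'}})$-bimodules are the $(\mathbb C\mathfrak S_b,\mathbb C\mathfrak S_{b'})$-bimodules in this category. These are the equivariant bundles on $\mathfrak S/\mathfrak S_b\times\mathfrak S/\mathfrak S_{b'}$, and tensor product becomes convolution.

A simple HC bimodule over $A$ has prime annihilators with the same support. So it gives a simple object in one category $\mathrm{HC}_\tau$.

Conversely, let $B$ be a torsion-free representative of a simple object, with left annihilator $I$. By Proposition 2.2, $A/I$ has a least nonzero ideal $J$. It kills every proper quotient of $B$, since these are small. So $JB$ is the unique simple bimodule representing our object. ∎

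*Proof of Theorem C.* For $\mathcal A=A/I_b$ or $A_\tau$, let $\mathcal A\text{-mod}^\circ$ be the category of finitely generated modules modulo those with nonzero annihilator. The least nonzero ideal of $\mathcal A$ is idempotent. So the simple objects of this category are the faithful simple modules.

HC bimodules act on these categories, and small ones act by zero. The action is exact. Indeed, an HC bimodule becomes projective over the quotient ring, so a nonzero ideal kills its higher Tor groups. Our Morita equivalence therefore identifies $(A/I_b)\text{-mod}^\circ$ with the $\mathfrak S_b$-equivariant objects of $A_\tau\text{-mod}^\circ$. Clifford theory now gives the parametrization, and Theorem A gives the left cells.

Write $M_b\in\mathscr M$ for the bimodule labeled by $b$. If $L$ has label $(b,N,\rho)$, then $L$ is a summand of $M_b\otimes N$. Also $M_b^\vee\otimes L$ is a sum of conjugates of $N$, and it contains $N$. So simples with conjugate $N$ lie in one right cell.

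Conversely, let $L'$ be a subquotient of $B\otimes L$. We may take $B$ to be simple. Then $B\cdot\operatorname{Ann}L=0$, so $B$ and $A/\operatorname{Ann}L'$ are supported in $\overline{S_\tau}$. If $L$ and $L'$ lie in one right cell, then they have the same type and $B\in\mathrm{HC}_\tau$. So $B$ is a summand of some $M_{b'}\otimes M_b^\vee$, and this preserves the orbit of $N$. ∎

## 6. Quiver varieties: special cases

In this section $Q$ is framed and $\chi$ is sufficiently positive. We write $\lambda$ for the highest weight, $\mu$ for the weight, and $B(\nu)$ for the canonical basis of the simple module $V_\nu$.

### 6.1. Dynkin quivers and loops

In types ADE every type is special, and it is determined by the weight $\nu$ of its framed summand. The group $\mathfrak S_\tau$ is trivial and $Y_\tau=B(\nu)_\mu$. So there are $\sum_\nu\dim(V_\nu)_\mu$ primitive ideals and $\sum_\nu\big(\dim(V_\nu)_\mu\big)^2$ simple Harish-Chandra bimodules, where $\nu\le\lambda$ is dominant.

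Next take one vertex of dimension $n$ with $g$ loops, and the type with $n$ distinct unframed summands of dimension 1. If $g=1$, then $Y_\tau$ is a point and $\mathrm{HC}_\tau=\operatorname{Rep}S_n$. If $g\geq2$, then $Y_\tau$ is the set of orderings of the summands. There is again one primitive ideal, but now the cell consists of $n!$ invertible bimodules.

### 6.2. Affine type A

We take $\chi$ to be Zariski generic as well, so that $A$ is the algebra of sections used in [W] (see [BL, §2]). The filtrations agree too, since $R$ maps onto the functions on the smooth quiver variety. For dominant $\mu$ this is in [BL, §2]. It follows in general because the reflection isomorphisms of [Ma] preserve traces of cycles.

A special type $(\nu,n)$ consists of a framed summand of weight $\nu$, $n$ distinct summands of dimension $\delta$, and vertex simples. In the slice quiver, the copies of $\delta$ are joined only to the framed summand. Thus $Y_\tau=B(\nu-n\delta)_\mu$, with trivial action of $S_n$.

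We use the following results from [W, §§5.2–5.3].

1. The Grothendieck group carries commuting actions of $\widehat{\mathfrak{sl}}_e$ and $\widehat{\mathfrak{sl}}_\ell$, and the first is given by complexes of HC bimodules. The simples are compatible with both string filtrations and carry commuting crystals. Koszul duality exchanges these crystals and preserves $n$.
2. The simples of type $(\nu,n)$ span a subquotient $\mathcal K$, which is a sum of copies of $V_{\nu-n\delta}$.
3. The highest weight simples of type $(\nu,0)$ are objects $H_C$, indexed by Lagrangian components $C$, and their supports are triangular with respect to this indexing.
4. The highest weight simples of type $(\nu,n)$ are objects $H_{C,\kappa}$, for partitions $\kappa$ of $n$. Here $H_{C,\kappa}$ is the unique summand of a convolution $H_C\star Z_\kappa$ whose support contains $C\times\Lambda^n$, where $\Lambda\subset\mathfrak N(\delta)$ is the attracting line. The operator $\star Z_\kappa$ commutes with $\widehat{\mathfrak{sl}}_\ell$.

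*Proof of Theorem D.* HC bimodules preserve category $\mathcal O$. The algebra $A(\delta)$ is a generalized Weyl algebra whose roots lie in one coset of $\mathbb Z$. So its category $\mathcal O$ has just one faithful simple $N_\delta$. In Theorem C we therefore have $N=N_0\boxtimes N_\delta^{\boxtimes n}$, and $\mathcal K$ has basis $(b,N_0,\rho)$ with $\rho\in\operatorname{Irr}S_n$.

We can treat any finite set of weights together, by taking $R$ for a large dimension vector and adding zero representations. The proofs in §5.3 then apply to bimodules between different weights. So the Chevalley generators of $\widehat{\mathfrak{sl}}_e$ act on $\mathcal K$ by matrices indexed by the $b$, with entries in $R(S_n)$. They do not change $N_0$.

Fix a weight and a string $\mathbf a$. The simples with string at least $\mathbf a$ span the sum of the images of the highest weight space under the monomials $f^{\mathbf a'}$ with $\mathbf a'\geq\mathbf a$. This span is stable under multiplication by $R(S_n)$ and under change of $N_0$. Since it is spanned by simples, if it contains $(b,N_0,\rho)$ then it contains every $(b,N_0',\rho')$.

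So the string depends only on $b$. There are $|B(\nu-n\delta)_\mu|$ strings, so the string also determines $b$. Finally, the string and $n$ together determine $\nu$. This proves the claim about left cells.

For right cells, note that the $\widehat{\mathfrak{sl}}_e$-crystal operators preserve both $N_0$ and the $\widehat{\mathfrak{sl}}_\ell$-string. So we need only consider the simples $H_{C,\kappa}$.

Over the leaf, the support of $H_{C,\kappa}$ is $\operatorname{supp}N_0\times\Lambda^n$. It contains $C\times\Lambda^n$ and lies in $\operatorname{supp}H_C\times\Lambda^n$. By triangularity, $N_0$ determines $C$. Each $N_0$ and each $C$ accounts for $|\operatorname{Irr}S_n|$ simples, so $C$ also determines $N_0$.

The classes $[H_C\star Z_\kappa]$ form a basis of the highest weight space, again by triangularity. Each step of the $\widehat{\mathfrak{sl}}_\ell$-string filtration is defined by the action alone. It is therefore spanned by the $[H_C\star Z_\kappa]$ with $H_C$ in the corresponding step. Being spanned by simples, it contains the $H_{C,\kappa}$ for these $C$, and by counting dimensions it contains no others.

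Thus $H_{C,\kappa}$ has the same $\widehat{\mathfrak{sl}}_\ell$-string as $H_C$. By level-rank duality the $H_C$ form a basis of a weight space in a simple $\widehat{\mathfrak{sl}}_\ell$-module, so this string determines $C$. This proves the claim about right cells. The last statement follows from (1). ∎
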